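\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\p}{{\mathfrak p}}
\title{Global rigidity of Anosov actions of class $C^{1+\varepsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $X$ be a compact nilmanifold on which $A=\Z^k$ acts by automorphisms, with a hyperbolic element and without rank-one factors. We show that an equivariant H\"older homeomorphism from $X$ onto a manifold with a $C^r$ action of $A$, where $r>1$, is a $C^s$ diffeomorphism for every $s<r$.

It follows that the global rigidity of Anosov actions on nilmanifolds holds in every class $C^r$ with $r>1$. For $C^\infty$ actions it was proved by Rodriguez Hertz and Wang (abelian groups) and by Brown, Rodriguez Hertz and Wang (lattices). The main step is that an arbitrary H\"older linear cocycle over $(X,A)$ has the same Lyapunov exponents for all invariant measures.

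The appendix gives, for each integer $r\ge1$, such an action of class $C^r$ which is not $C^r$-conjugate to an affine one. In particular, rigidity fails in class $C^1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a closed manifold and $A$ a group acting on it by diffeomorphisms. The word ``H\"older'' refers to an unspecified positive exponent. For non-integral $r$ the symbol $C^r$ denotes the usual H\"older class.

An $A$-{\sl bundle} is a H\"older real vector bundle $V$ on $X$, together with a lifting of the action to an action by H\"older bundle automorphisms. Its sections form a semi-linear representation of $A$ over the ring of H\"older functions. In dynamics the same object is called a linear cocycle. We embed $V$ into a trivial Euclidean bundle $X\times\R^\nu$, and denote by $a_x$ the matrix of the orthogonal projection onto $V_x$ followed by $a:V_x\to V_{ax}$. Thus $(ab)_x=a_{bx}b_x$. The main example is $f^*TM$, where $A$ acts on $M$ by $C^r$ diffeomorphisms, $r>1$, and $f:X\to M$ is an equivariant H\"older map.

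\subsection{} \label{setting}
From now on $X=N/\Gamma$, where $N$ is a simply connected nilpotent Lie group with Lie algebra $\n$ and $\Gamma$ is a lattice. The group $A\cong\Z^k$ acts on $N$ by automorphisms preserving $\Gamma$. We assume that
\begin{itemize}
\item[(A1)] some element of $A$ is {\sl hyperbolic}, i.e., has no eigenvalue of modulus one on $\n$;
\item[(A2)] for each character $\zeta:A\to\C^\times$ occurring in $(\n/[\n,\n])\otimes\C$, the group $\zeta(A)$ has rank at least two.
\end{itemize}
Condition (A2) is the usual absence of {\sl rank-one factors}: there is no quotient nilmanifold of positive dimension on which a subgroup of finite index acts through a cyclic group.

Let $A$ act on a closed manifold $M$ by $C^r$ diffeomorphisms, $1<r\le\infty$. We prove (Theorem \ref{main}) that
\begin{quote}\it
every equivariant H\"older homeomorphism $f:X\to M$ is a diffeomorphism of class $C^s$ for all $s<r$.
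\end{quote}

Most of the work concerns an arbitrary $A$-bundle $V$. First we show (Proposition \ref{scalar} and Corollary \ref{det}) that the Jacobians of its Oseledets subbundles are measurably cohomologous to constants. This step is an analogue of the argument by which Rovinsky \cite[Lemmas 4.1 and 5.2]{Ro} shows that semi-linear representations of the monomial substitutions are constant. He trivializes a cocycle along one contraction by an infinite product. The commutation relations force the other substitutions to respect this trivialization, and what remains is constant because it is invariant under a dense group of translations. We use measurable functions in place of formal series. The role of the roots of unity is played by the unstable group of a point on a wall of a Weyl chamber.

This bounds the exponents at a fixed point from below by those of the Haar measure (Lemma \ref{lower}). Along certain walls the opposite bound holds (Lemma \ref{upper}), and the two together force equality. As a result (Theorem \ref{split}), $V$ is a sum of continuous subbundles, on each of which $A$ has a single uniform growth rate.

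For $V=f^*TM$ this shows that $f$ carries the orbits of certain subgroups $N_\chi\subset N$ to $C^r$ submanifolds. The natural homeomorphism between any two of them can be approximated, with exponentially small error, by maps whose $C^r$ norms grow very slowly (Lemma \ref{compare}). It is therefore of class $C^s$, and the regularity of $f$ follows by averaging.

\subsection{}
The question comes from the conjecture of Katok and Spatzier that irreducible Anosov actions of higher rank are smoothly conjugate to algebraic ones. On a nilmanifold a H\"older conjugacy exists already for $C^1$ actions, by the theorems of Franks and Manning, and the problem is its differentiability. Rodriguez Hertz \cite{RH} settled it for toral actions of large rank. Fisher, Kalinin and Spatzier \cite{FKS} did so when each Weyl chamber contains an Anosov element. Rodriguez Hertz and Wang \cite{RW} showed that one Anosov element is enough, and Brown, Rodriguez Hertz and Wang \cite{BRW} deduced the rigidity of Anosov actions of higher rank lattices.

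The theorems of \cite{RW,BRW} concern $C^\infty$ actions, and the regularity argument uses derivatives of high order. The results in low regularity known to us need additional hypotheses, such as one-dimensional coarse Lyapunov foliations \cite{SV}. Corollaries \ref{abelian} and \ref{lattice} extend both theorems to all $r>1$ with no additional hypothesis. Even for $r=\infty$, Theorem \ref{main} goes beyond \cite{RW}, since no element is assumed to be Anosov on $M$. For a single diffeomorphism, H\"older conjugacy to a hyperbolic automorphism does not imply the Anosov property \cite{Go}.

Several steps have precedents. The limits of \S\ref{contr} are known as stable holonomies. They were applied to higher rank cocycles in \cite{KNT,DK,DX}, under smallness or bunching conditions in the non-commutative case. Theorem \ref{split} has no such condition. The passage from measurable to periodic data in Lemma \ref{lower} is in the spirit of \cite{Bu}, and the averaging in Lemma \ref{upper} is suggested by \cite{BFH}. The deduction of domination from constant periodic data is due to DeWitt and Gogolev \cite{DG}. The use of exponential mixing for elements close to a wall comes from \cite{FKS,RW}, and Lemma \ref{along} is a variant of the theorem of Bochner and Montgomery \cite{BM}.

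\subsection{}
Appendix \ref{sharp} shows that the result cannot be improved to $s=r$. For each integer $r\ge1$ we construct a $C^r$ Anosov action of $\Z^2$ on $\T^6$ whose linearization satisfies (A1) and (A2), but which is not $C^r$-conjugate to an affine action. The case $r=1$ shows that the hypothesis $r>1$ is needed for differentiability.

\section{Commuting automorphisms of a nilmanifold} \label{prelim}

We write $A$ multiplicatively and regard it as a lattice in the Euclidean space $A_\R=A\otimes\R$. The manifold $X$ carries the Haar probability measure, the base point $o=\Gamma$, and the distance $d$ given by a right-invariant Riemannian metric on $N$. Thus $d(gx,x)\le|g|:=\|\log g\|$.

Suppose that a subgroup of finite index in $A$ acts linearly on $\R^m$. Let $\zeta_1,\dots,\zeta_m$ be the diagonal characters of a triangular form over $\C$. The functions $\log|\zeta_j|$ extend to linear forms on $A_\R$, called the {\sl weights}. Their list, with multiplicities, is the {\sl spectrum}.

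In particular, $\n=\bigoplus_\chi\n_\chi$, where $\chi$ runs over the weights. The norm of $a$ on $\n_\chi$ is $e^{\chi(a)+o(|a|)}$, and $[\n_\chi,\n_{\chi'}]\subset\n_{\chi+\chi'}$. By (A1), no weight is zero. The kernels of the weights are the {\sl walls}, and they divide $A_\R$ into {\sl chambers}. For $\gamma\in A_\R$ and a non-zero linear form $\chi$ set
$$N^\pm_\gamma=\exp\bigoplus_{\pm\chi'(\gamma)>0}\n_{\chi'},\qquad
N_\chi=\exp\bigoplus_{c>0}\n_{c\chi}.$$

If the Lie algebra of a simply connected nilpotent group is the direct sum of two subalgebras, then multiplication of the corresponding subgroups is a diffeomorphism onto the group (cf.\ \cite[\S3.1]{RW}). So $N=N_b^-N_b^+=N_b^+N_b^-$ for hyperbolic $b$. Let $\gamma$ lie on exactly one wall $\ker\chi$. Let $b,b'$ lie in the two chambers adjacent to $\gamma$, with $\chi(b)<0<\chi(b')$. Then $N_\chi$ and $N_{-\chi}$ normalize $N^\pm_\gamma$, and
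\begin{equation}\label{wall}
\begin{gathered}
N_b^-=N_\gamma^-N_\chi,\quad N_b^+=N_{-\chi}N_\gamma^+,\quad
N_{b'}^-=N_\gamma^-N_{-\chi},\quad N_{b'}^+=N_\chi N_\gamma^+,\\
N_\chi N_{-\chi}=N_{-\chi}N_\chi.
\end{gathered}
\end{equation}

The lattice $\Gamma$ defines a rational structure on $N$. The points of $N(\Q)o$ are called {\sl rational}. They have finite $A$-orbits, and they include all periodic points of hyperbolic elements.

The space $\n$ is the direct sum of its rational {\sl primary components}. The complexification of such a component is the sum of the generalized eigenspaces of all Galois conjugates of one character $\zeta$. We call the component {\sl large} if $\zeta(A)$ has rank at least two. By (A2), the large components span $\n$ modulo $[\n,\n]$.

\begin{lemma}\label{ergodic}
\begin{enumerate}
\item Each large component has two non-proportional weights.
\item If $\gamma$ lies on exactly one wall, then $N_\gamma^+$ acts on $X$ uniquely ergodically.
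\item If $\n$ is generated by one primary component $\p$, then $N_\chi$ acts uniquely ergodically for each weight $\chi$ of $\p$.
\end{enumerate}
\end{lemma}
{\it Proof.} The values of $\zeta$ are units in a number field. The logarithmic embedding of the units has finite kernel and discrete image. If all weights of the component were proportional, the image of $\zeta(A)$ would lie on a line and have rank at most one. This proves (1).

By Green's criterion \cite{AGH}, applied to a general one-parameter subgroup, a connected subgroup of $N$ is uniquely ergodic if the image of its Lie algebra in $\n/[\n,\n]$ lies in no proper rational subspace. If the complexification of a rational subspace contains a generalized eigenspace, then it contains all its conjugates. This gives (3).

In case (2), each large component has a weight not vanishing at $\gamma$, by (1). The sum of its weights is zero, so one of them is positive at $\gamma$. The same criterion applies. \qed

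\section{Measurable cocycles of degree one}

Let ${\mathcal M}$ be the space of measurable real functions on $X$ modulo null functions, with the topology of convergence in measure. The group $N$ acts on it continuously. For $g\in N$ set $\partial_g\psi=\psi\circ g-\psi$. In this section a {\sl cocycle} is a family $(\phi_a)_{a\in A}$ in ${\mathcal M}$ with $\phi_{ab}=\phi_a\circ b+\phi_b$.

\subsection{Limits along contractions} \label{contr}
We call a cocycle {\sl tame} if, for each $b\in A$ outside some finite union of hyperplanes containing the walls, the limit
$$H^b_u=-\lim_{n\to\infty}\partial_u\phi_{b^n}$$
exists in ${\mathcal M}$, uniformly for $u$ in compact subsets of $N_b^-$. Then $H^b_u$ is continuous in $u$, and $H^b_{uv}=H^b_u\circ v+H^b_v$.

Tame cocycles form a group. It contains the cocycles $\lambda(a)+\psi\circ a-\psi$, where $\lambda\in{\rm Hom}(A,\R)$ and $\psi\in{\mathcal M}$. For these $H_u^b=\partial_u\psi$, since
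$\partial_u(\psi\circ b^n)=(\partial_{b^n(u)}\psi)\circ b^n\to0$.

\begin{lemma}\label{indep}
For a tame cocycle and any $a\in A$ one has
\begin{equation}\label{equiv}
H^b_{a(u)}\circ a=H^b_u+\partial_u\phi_a.
\end{equation}
Moreover, $H_u^b=H_u^{b'}$ whenever both are defined.
\end{lemma}
{\it Proof.} Apply $-\partial_u$ to the identity $\phi_{b^n}\circ a+\phi_a=\phi_a\circ b^n+\phi_{b^n}$ and pass to the limit. This gives (\ref{equiv}). Now take $a=b'^{\,n}$ in (\ref{equiv}). As $a(u)\to1$, the left side tends to zero, while the right side tends to $H_u^b-H_u^{b'}$. \qed

\begin{proposition}\label{scalar}
Every tame cocycle has the form $\phi_a=\lambda(a)+\psi\circ a-\psi$ with $\lambda\in{\rm Hom}(A,\R)$ and $\psi\in{\mathcal M}$.
\end{proposition}
{\it Proof.} Let ${\mathcal G}$ be the group of transformations $(x,t)\mapsto(gx,t+\eta(x))$ of $X\times\R$, where $g\in N$ and $\eta\in{\mathcal M}$. The constants form a central subgroup $\R$. The assignment $u\mapsto(u,H_u^b)$ lifts $N_b^-$ isomorphically to a subgroup $\tilde N_b^-$ of ${\mathcal G}$. By Lemma \ref{indep} these liftings agree on intersections. So $\tilde N_\chi$, $\tilde N_\gamma^\pm$ and $\tilde N_b^+=\tilde N^-_{b^{-1}}$ are well defined.

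Let $\gamma,\chi,b,b'$ be as in (\ref{wall}). The group generated by $\tilde N_\chi$ and $\tilde N_{-\chi}$ normalizes $\tilde N_\gamma^+$. An element $(1,\eta)$ of this group therefore commutes with $\tilde N_\gamma^+$. This means that $\eta$ is $N_\gamma^+$-invariant, so it is constant by Lemma \ref{ergodic}. Hence $\R\tilde N_\chi\tilde N_{-\chi}=\R\tilde N_{-\chi}\tilde N_\chi$, and
$$\R\tilde N_b^-\tilde N_b^+
=\R\tilde N_\gamma^-\tilde N_\chi\tilde N_{-\chi}\tilde N_\gamma^+
=\R\tilde N_\gamma^-\tilde N_{-\chi}\tilde N_\chi\tilde N_\gamma^+
=\R\tilde N_{b'}^-\tilde N_{b'}^+.$$
Any two chambers are joined by a chain of adjacent ones, so this set does not depend on $b$. It is then stable under left multiplication by all the groups $\tilde N_b^\pm$. Thus it is a group, and it is a central extension of $N$ by $\R$.

One decomposition $N=N_b^-N_b^+$ provides a continuous section $g\mapsto(g,H_g)$ of this extension. We have
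$$H_{gg'}=H_g\circ g'+H_{g'}+c(g,g')$$
with a continuous real 2-cocycle $c$ on $N$. Choose a jointly measurable representative $H(g,x)$. By Fubini's theorem there is $x_0\in X$ such that the function $\Psi(g)=H(g,x_0)$ satisfies
\begin{equation}\label{fub}
\Psi(gg')=H(g,g'x_0)+\Psi(g')+c(g,g')\quad\mbox{for almost all }(g,g').
\end{equation}
Let $\Gamma_0\subset N$ be the stabilizer of $x_0$ and let $\delta\in\Gamma_0$. Replace $g'$ by $g'\delta$ in (\ref{fub}) and subtract. Since $c(g,g'\delta)-c(g,g')=c(gg',\delta)-c(g',\delta)$, the function
$$g\longmapsto\Psi(g\delta)-\Psi(g)-c(g,\delta)$$
is almost everywhere equal to a constant $l(\delta)$. It follows that $c(\delta,\delta')=l(\delta\delta')-l(\delta)-l(\delta')$.

Restriction to a cocompact lattice is injective on continuous cohomology with real coefficients. So, after adding constants to the $H_g$, we may assume that $c=0$. Then $l$ is a homomorphism $\Gamma_0\to\R$, and it extends to $N$ by Malcev's theorem. The formula $\psi(gx_0)=\Psi(g)-l(g)$ defines an element of ${\mathcal M}$. By (\ref{fub}), $H_g=\partial_g\psi+l(g)$ for almost all $g$, and by continuity for all $g$.

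Thus each $H_u^b-\partial_u\psi$ is constant. Put $\eta=\phi_a-\psi\circ a+\psi$. By (\ref{equiv}), $\partial_u\eta$ is constant for $u\in N_b^\pm$. This constant is zero, because $\eta\circ u$ and $\eta$ have the same distribution. So $\eta$ is $N$-invariant, i.e., constant. \qed

\subsection{Jacobians of Oseledets subbundles}
Let $V$ be an $A$-bundle. The multiplicative ergodic theorem for $\Z^k$ (see \cite{BRW2}) gives a measurable invariant splitting $V=\bigoplus_\lambda V^\lambda$ over an invariant set of full measure, whose points we call {\sl regular}. Here the $\lambda$ are linear forms on $A_\R$, and
$$\lim_{n\to\pm\infty}\tfrac1n\log\|a^nv\|=\lambda(a)\quad\mbox{for }0\ne v\in V^\lambda_x.$$
These forms, with multiplicities ${\rm rk}\,V^\lambda$, make up the {\sl Haar spectrum} of $V$.

For a sum $F$ of some of the $V^\lambda$ set $\phi_a^F(x)=\log|\det(a:F_x\to F_{ax})|$, and let $\lambda^F$ be the sum of the corresponding forms, with multiplicities. If $E$ and $F$ have no common summand, then
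\begin{equation}\label{angle}
\phi_a^{E\oplus F}=\phi_a^E+\phi_a^F+\beta\circ a-\beta,\qquad
\beta=\log\|\omega_E\wedge\omega_F\|\le0,
\end{equation}
where $\omega_E,\omega_F$ are unit volume elements. We say that $F$ is {\sl slow} for $b$ if $F=\bigoplus_{\lambda(b)<t}V^\lambda$ for some $t$. The next lemma is a form of Ruelle's perturbation theorem \cite{Ru}.

\begin{lemma}\label{ruelle}
Let $F$ be slow for a hyperbolic element $b$, and let $B\subset N_b^-$ be compact. There are $\kappa>0$ and a finite measurable function $K$ such that
$$|\phi_b^F(b^n(ux))-\phi_b^F(b^nx)|\le K(x)e^{-\kappa n}$$
whenever $n\ge0$, $u\in B$, and both $x$ and $ux$ are regular.
\end{lemma}
{\it Proof.} Let $E$ be the sum of the remaining $V^\lambda$, and let $\theta$ be a H\"older exponent for $V$ and $b$. Choose $t$ and $\kappa$ so that $|\lambda(b)-t|\ge3\kappa$ for all $\lambda$, and $|b^n(u)|^\theta=O(e^{-4\kappa n})$ on $B$. Below, the implied constants may depend measurably on $x$.

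The Lyapunov norms $\|\cdot\|_n$ on $V_{b^nx}$ (see \cite[\S2.2]{Ka}) make $E$ and $F$ orthogonal and satisfy $\|\cdot\|\le\|\cdot\|_n\le O(e^{\kappa n})\|\cdot\|$. In these norms $b$ multiplies lengths by at most $e^{t-2\kappa}$ on $F$, and by at least $e^{t+2\kappa}$ on $E$.

For large $n$ identify $V_{b^n(ux)}$ with $V_{b^nx}$ by orthogonal projection. The actions of $b$ along the two orbits then differ by $O(e^{-3\kappa n})$ in the Lyapunov norms. On the cone
$$C_n=\{v:\ \|v_E\|_n>e^{-2\kappa n}\|v_F\|_n\}$$
the resulting error is $O(e^{-\kappa n})\|v_E\|_n$. So, for $n\ge n_0(x)$, the action along the orbit of $ux$ sends $C_n$ into $C_{n+1}$ and multiplies $\|v_E\|_n$ by at least $e^{t+\kappa}$. The vectors of $C_n$ therefore have exponent at least $t$, and $F_{b^n(ux)}$ does not meet $C_n$.

It follows that the distance between $F_{b^n(ux)}$ and $F_{b^nx}$ is $O(e^{-\kappa n})$, which gives the estimate for $n\ge n_0(x)$. The remaining $n$ are covered by the boundedness of $\phi_b^F$. \qed

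\begin{corollary}\label{det}
For every sum $F$ of Oseledets subbundles there is $\psi^F\in{\mathcal M}$ such that
$$\phi^F_a=\lambda^F(a)+\psi^F\circ a-\psi^F.$$
If $F$ is slow for a hyperbolic $b$, then for any such $\psi^F$ and almost all $x$ the function $u\mapsto\psi^F(ux)$ is locally essentially bounded on $N_b^-$.
\end{corollary}
{\it Proof.} If $F$ is slow for $b$, then by Lemma \ref{ruelle} the limit $H_u^b$ for $\phi^F$ exists, locally uniformly in $u$. Moreover, for $u\in B$ it is bounded almost everywhere by a constant multiple of $K$.

Let $b$ be hyperbolic and separate the forms $\lambda$. By (\ref{angle}), an arbitrary $\phi^F$ is, up to a coboundary, an integral combination of the cocycles of subbundles slow for $b$. So $\phi^F$ is tame and Proposition \ref{scalar} applies. The constant is $\lambda^F(a)$, since both are equal to the limit in measure of $\frac1n\phi^F_{a^n}$. The last assertion follows from $H_u^b=\partial_u\psi^F$ and Fubini's theorem. \qed

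\section{Local problem: the spectrum at a fixed point}

Let $V$ be an $A$-bundle of rank $m$. Let $\lambda_1,\dots,\lambda_m$ be its Haar spectrum and $\mu_1,\dots,\mu_m$ the spectrum of the fibre $V_o$. Denote by $S_i(\gamma)$ the sum of the $i$ largest numbers among the $\lambda_j(\gamma)$, and by $S_i^o(\gamma)$ the same sum for the $\mu_j(\gamma)$.

\begin{lemma}\label{lower}
One has $S_i^o(\gamma)\ge S_i(\gamma)$ for all $i$ and all $\gamma\in A_\R$.
\end{lemma}
{\it Proof.} By homogeneity and continuity we may take $\gamma=b\in A$ hyperbolic. The function $i\mapsto S_i^o(b)$ is concave, while $i\mapsto S_i(b)$ is affine between consecutive coranks of slow subbundles. So we may assume that $V=E\oplus F$, where $F$ is slow for $b$, $E$ is slow for $b^{-1}$, and ${\rm rk}\,E=i$. Then $S_i(b)=\lambda^E(b)$.

By (\ref{angle}) we can take $\psi^V=\psi^E+\psi^F+\beta$. Then $\psi':=\psi^V-\psi^F\le\psi^E$, and for almost all $z$
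\begin{equation}\label{ends}
\log\|\wedge^i(b^n)_z\|\ge\phi^E_{b^n}(z)\ge nS_i(b)+\psi'(b^nz)-\psi^E(z).
\end{equation}
Write $N^\pm=N_b^\pm$. Both $V$ and $F$ are slow for $b$. By Corollary \ref{det} and Fubini's theorem, the numbers
$$K_1(v)=\mathop{\rm ess\,sup}_{q\in N^+,\,|q|\le1}|\psi^E(qvo)|,\qquad
K_2(w)=\mathop{\rm ess\,sup}_{p\in N^-,\,|p|\le1}|\psi'(pwo)|$$
are finite for almost all $v\in N^-$ and $w\in N^+$.

Given $v,w$ and $n$, there are unique $p_n\in N^-$ and $q_n\in N^+$ with $q_nb^n(v)=p_nw$. As $n\to\infty$ we have $p_n\to1$ and $q_n\to w$. Set
$$z_n=b^{-n}(q_n)vo,\quad\mbox{so that}\quad b^nz_n=p_nwo.$$
For each $n$ the map $(v,w)\mapsto b^{-n}(q_n)v$ is a diffeomorphism $N^-\times N^+\to N$. So we can fix $(v,w)$ for which all the $z_n$ avoid the exceptional null sets. Then (\ref{ends}) gives, for all large $n$,
$$\log\|\wedge^i(b^n)_{z_n}\|\ge nS_i(b)-K_1(v)-K_2(w).$$

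On the other hand, $b^jz_n=b^{j-n}(q_n)b^j(v)o$. This point lies in a prescribed neighbourhood of $o$ for all but a bounded number of $j\in[0,n]$. Given $\varepsilon>0$, choose a norm on $\wedge^i\R^\nu$ in which $\|\wedge^ib_x\|\le e^{S_i^o(b)+\varepsilon}$ for $x$ near $o$. We get
$\log\|\wedge^i(b^n)_{z_n}\|\le n(S_i^o(b)+\varepsilon)+O(1)$, and the lemma follows. \qed

\medskip

For $\gamma\in A_\R$ choose $a_n\in A$ at bounded distance from $n\gamma$, with $a_0=1$. The sequence $M_n=\max_x\log\|(a_n)_x\|$ is subadditive up to a bounded error, so $M_n/n$ has a limit $\Lambda(V,\gamma)$. The elements $a_{j+1}a_j^{-1}$ form a finite set. Write $a_n$ as their product and change the factors one at a time. This gives
\begin{equation}\label{tele}
\|(a_n)_x-(a_n)_y\|\le e^{n\Lambda(V,\gamma)+o(n)}\max_{0\le j<n}d(a_jx,a_jy)^\theta
\end{equation}
for some $\theta>0$, uniformly in $x$ and $y$.

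\begin{lemma}\label{upper}
If $N_\chi$ acts uniquely ergodically and $\chi(\gamma)=0$, then $S_i^o(\gamma)\le S_i(\gamma)$ for all $i$.
\end{lemma}
{\it Proof.} Replacing $V$ by $\wedge^iV$, we may assume that $i=1$. Clearly $S_1^o(\gamma)\le\Lambda:=\Lambda(V,\gamma)$, so it is enough to bound $\Lambda$. Set $\ell(a,x)=\log\|a_x\|$. Then
$$\ell(ab,x)\le\ell(a,bx)+\ell(b,x),\qquad|\ell(a,x)|\le C|a|.$$
One has $\frac1q\int\ell(a_q,x)dx\to S_1(\gamma)$. For rational $\gamma$ this follows from the multiplicative ergodic theorem, and the displayed inequalities extend it to all $\gamma$.

Fix $\varepsilon>0$, an element $c\in A$ with $\chi(c)>0$, and a ball $B\subset N_\chi$. Let $x_n$ be a point where $\ell(a_n,\cdot)$ is maximal. Put $p=\lceil\varepsilon n\rceil$ and $y=c^{-p}(u)x_n$, where $u\in B$. For $j\le n$ the elements $a_j^{\pm1}$ have norm $e^{o(n)}$ on the Lie algebra of $N_\chi$. So the distances $d(a_jx_n,a_jy)$ are exponentially small in $n$. By (\ref{tele}), $\ell(a_n,y)\ge M_n-1$ for large $n$.

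Now let $z(u)=c^{2p}y=c^p(u)\cdot c^{2p}x_n$. As $c$ commutes with $a_n$,
$$\ell(a_n,z(u))\ge n(\Lambda-C'\varepsilon)-o(n),$$
where $C'$ does not depend on $\varepsilon$. If $n$ is a multiple of a fixed $q$, we also have
$$\ell(a_n,z(u))\le\sum_{0\le j<n/q}\bigl(\ell(a_q,a_{jq}z(u))+C'\bigr).$$

Let $u$ be distributed in $B$ according to the Haar measure. Translating $a_jz(u)$ by a fixed $v\in N_\chi$ amounts to translating $u$ by $c^{-p}a_j^{-1}(v)$, which tends to $1$ uniformly in $j\le n$. So every weak limit of the distributions of $a_jz(u)$ is $N_\chi$-invariant. Hence these distributions tend to the Haar measure of $X$, uniformly in $j\le n$. Averaging over $u$ and letting $n\to\infty$, we obtain
$$\Lambda-C'\varepsilon\le\frac1q\Bigl(\int\ell(a_q,x)dx+C'\Bigr).$$
It remains to let $q\to\infty$ and $\varepsilon\to0$. \qed

\begin{proposition}\label{local}
If $\n$ is generated by one large primary component, then the spectrum of $V_o$ coincides with the Haar spectrum of $V$.
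\end{proposition}
{\it Proof.} Lemma \ref{lower}, applied to $\pm\gamma$, gives $S_m^o=S_m$. So the vector $(\mu_j(\gamma))_j$ majorizes $(\lambda_j(\gamma))_j$. By Karamata's inequality the quadratic form
$$Q(\gamma)=\sum_j\mu_j(\gamma)^2-\sum_j\lambda_j(\gamma)^2$$
is non-negative, and it vanishes exactly when the two vectors agree up to order. By Lemmas \ref{ergodic} and \ref{upper}, $Q$ vanishes on two distinct hyperplanes. The zeros of a non-negative quadratic form make up a linear subspace, so $Q=0$. Now take a $\gamma$ that separates the distinct forms among the $\lambda_j$ and $\mu_j$. \qed

\section{Splitting of $A$-bundles: reduction to the local problem}

\begin{lemma}\label{periodic}
The spectrum of the fibre $V_x$ of an $A$-bundle is the same for all rational points $x$.
\end{lemma}
{\it Proof.} Let $\p$ be a large primary component and $L\subset N$ the rational subgroup generated by $\exp\p$. For a rational point $x$ the orbit $Lx$ is a compact nilmanifold with base point $x$. The stabilizer of $x$ in $A$ acts on it by automorphisms. This action satisfies (A1), (A2) and the hypothesis of Proposition \ref{local}. So the spectrum of $V_x$ is the Haar spectrum of $V|_{Lx}$.

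The latter does not change when the acting group is replaced by a subgroup of finite index, so it depends only on the orbit $Lx$. Thus the spectrum of $V_x$ is constant along the orbits of $L(\Q)$. By (A2), the groups $L(\Q)$ for the various $\p$ generate the nilpotent group $N(\Q)$ modulo its commutator subgroup. Hence they generate $N(\Q)$. \qed

\medskip

We need three known facts about a hyperbolic automorphism $b$ of $X$ and a H\"older linear cocycle over it.
\begin{itemize}
\item[(K)] If all Lyapunov exponents at all periodic points are at most $t$, then $\|(b^n)_x\|\le e^{nt+o(n)}$ uniformly in $x$ (\cite{Ka}, Theorem 1.3 and the remark on vector bundles).
\item[(D)] Suppose that the ratio of the $(i+1)$-st to the $i$-th singular value of $b^n$ on $V_x$ is at most $C\tau^n$ for all $x$ and $n\ge0$, where $\tau<1$. Then $V$ has a dominated splitting of index $i$ \cite{BG}. Such a splitting is unique and H\"older.
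\item[(S)] For each $\delta>0$ there is $n_0$ such that every orbit segment of length $n$ is $\delta$-shadowed by a periodic orbit of period $n+n_0$ (specification, \cite[\S18.3]{KH}).
\end{itemize}

\begin{theorem}\label{split}
Every $A$-bundle $V$ is a direct sum of $A$-invariant H\"older subbundles $V_\lambda$, indexed by linear forms on $A_\R$, such that
$$\|av\|=e^{\lambda(a)+o(|a|)}\|v\|\quad\mbox{uniformly in }v\in V_\lambda.$$
In particular, $V$ has the same Lyapunov exponents for all invariant measures.
\end{theorem}
{\it Proof.} We argue as in \cite{DG}. Choose a hyperbolic $b$ separating the weights of the common spectrum of Lemma \ref{periodic}. Let $T_i$ be the sum of the $i$ largest values of this spectrum at $b$. By (K), $\|\wedge^i(b^n)_x\|\le e^{nT_i+o(n)}$.

Given $x$ and $n$, apply (S) to the segment $(b^jx)_{-n\le j\le2n}$ with a small $\delta$. We get a point $y$ of period $3n+O(1)$. By hyperbolicity, $d(b^jx,b^jy)\le Ce^{-\kappa n}$ for $0\le j\le n$, with $C,\kappa>0$ independent of $x$ and $n$. The return map on $\wedge^iV_y$ has spectral radius $e^{3nT_i+O(1)}$. Applying the upper bound to its last $2n+O(1)$ factors, we find that $\|\wedge^i(b^n)_y\|\ge e^{nT_i-o(n)}$. By (\ref{tele}) the same bound holds at $x$.

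Thus the $i$-th singular value of $b^n$ on $V_x$ is $e^{n(T_i-T_{i-1})+o(n)}$, uniformly in $x$. By (D), $V$ is a sum of H\"older subbundles $V_\lambda$, one for each weight. They are $A$-invariant, by the uniqueness of dominated splittings. At a rational point $V_\lambda$ has the single weight $\lambda$.

Choose hyperbolic elements $b_1,\dots,b_k$ generating a subgroup of finite index, and apply (K) to the $b_j^{\pm1}$ on $V_\lambda$. This gives $\|a|V_\lambda\|\le e^{\lambda(a)+o(|a|)}$ for all $a$. The same inequality for $a^{-1}$ gives the lower bound. \qed

\section{Main theorem} \label{sec-main}

In this section $A$ acts on a closed manifold $M\subset\R^\nu$ by $C^r$ diffeomorphisms, and $f:X\to M$ is an equivariant homeomorphism of H\"older exponent $\theta$. We fix non-integral numbers $1<s<r<\infty$.

A general subgroup of rank two in $A$ lies in no wall, and by (A2) all its non-trivial elements are ergodic (cf.\ \cite[\S2.5]{RW}). It again satisfies (A1) and (A2), and we replace $A$ by it. By a theorem of Gorodnik and Spatzier \cite{GS}, for such an action there are $C,\eta>0$ with
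$$\Bigl|\int g_1\cdot(g_2\circ a)-\int g_1\int g_2\Bigr|\le Ce^{-\eta|a|}\|g_1\|_{\rm Lip}\|g_2\|_{\rm Lip}$$
for all $a\in A$ and all Lipschitz functions $g_1,g_2$. Taking bump functions, we obtain $\kappa>0$ with the following property. For all sufficiently large $a$ and all $x,y\in X$ there is $z\in X$ such that
\begin{equation}\label{mix}
d(z,x)\le e^{-\kappa|a|},\qquad d(az,ay)\le e^{-\kappa|a|}.
\end{equation}

\begin{lemma}\label{interp}
Let $g$ and $g_n$ be maps from a closed ball or a closed manifold to $\R^\nu$. Suppose that $\|g-g_n\|_{C^0}\le Ce^{-\alpha n}$ and $\|g_n\|_{C^l}\le Ce^{\beta n}$, where $\alpha,\beta,l>0$. Then $g$ is of class $C^t$ for all $t<l\alpha/(\alpha+\beta)$, and its norm is bounded in terms of these constants and the domain.
\end{lemma}
{\it Proof.} Apply the interpolation inequality $\|h\|_{C^t}\le C'\|h\|_{C^0}^{1-t/l}\|h\|_{C^l}^{t/l}$ to $h=g_{n+1}-g_n$, and sum over $n$. \qed

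\medskip

Theorem \ref{split}, applied to $f^*TM$, gives a continuous splitting $TM=\bigoplus V_\lambda$. For a weight $\chi$ of $\n$ and $x\in X$ set
$$V_{[\chi]}=\bigoplus_{c>0}V_{c\chi},\qquad
f_x:N_\chi\to M,\quad f_x(u)=f(ux),\qquad W_x=f_x(N_\chi).$$

\begin{lemma}\label{leaves}
One has ${\rm rk}\,V_{[\chi]}=\dim N_\chi$, and $TM$ is the direct sum of the distinct $V_{[\chi]}$. The leaves $W_x$ are uniformly $C^r$ immersed submanifolds tangent to $V_{[\chi]}$.
\end{lemma}
{\it Proof.} Let $b$ be a hyperbolic element at which no non-zero $\lambda$ vanishes, and set $V_b^\pm=\bigoplus_{\pm\lambda(b)>0}V_\lambda$. For $u\in N_b^-$ close to $1$, the $b$-orbit of $f(uo)$ stays near the fixed point $f(o)$ and tends to it exponentially, because $f$ is H\"older. So $f(uo)$ lies on the local strong stable manifold of $f(o)$, which is tangent to $V_b^-$. As $f$ is injective, $\dim N_b^-\le{\rm rk}\,V_b^-$. Similarly, $\dim N_b^+\le{\rm rk}\,V_b^+$. Hence $TM=V_b^-\oplus V_b^+$, and $b$ is Anosov on $M$. Its stable and unstable leaves are the sets $f(N_b^\mp x)$, and they are uniformly $C^r$ by the stable manifold theorem \cite{HPS}.

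Choose two such elements $b,b'$, close in direction to a ray of $\ker\chi$, with $\chi(b)<0<\chi(b')$. Then $N_b^-\cap N_{b'}^+=N_\chi$ and $V_b^-\cap V_{b'}^+=V_{[\chi]}$. In a chart at $f(x)$, thicken the local unstable disc of $b'$ along a complement of $V_b^-+V_{b'}^+$. The thickened disc meets the local stable disc of $b$ transversally. The intersection is a $C^r$ disc $D_x$, tangent to $V_{[\chi]}$ at $f(x)$, with bounds independent of $x$.

The map $f_x$ embeds a fixed neighbourhood of $1$ into $D_x$, so $\dim N_\chi\le{\rm rk}\,V_{[\chi]}$. Summing over the distinct $N_\chi$ shows that all these inequalities are equalities. By invariance of domain, the image of a small ball under $f_x$ is a neighbourhood of $f(x)$ in $D_x$. Its size is bounded below, since $f^{-1}$ is uniformly continuous. \qed

\medskip

Fix $\chi$. Near $f(x)$ the leaf $W_x$ is a graph over its tangent space. Projecting onto this graph, we get $\delta>0$, a ball $B_0\subset N_\chi$, and maps
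$$\pi_x:\{q\in\R^\nu:\ \|q-f(x)\|<\delta\}\longrightarrow W_x$$
with uniformly bounded $C^r$ norms. We may assume that $f_x(B_0)$ lies within $\delta/2$ of $f(x)$ and is fixed pointwise by $\pi_x$. For any two points $x,y\in X$ define
$$\Phi_{x,y}:f_x(B_0)\longrightarrow W_y,\qquad f(ux)\longmapsto f(uy).$$

\begin{lemma}\label{compare}
The map $\Phi_{x,y}$ is of class $C^s$ on a disc in $W_x$ centred at $f(x)$. The radius of the disc and the bound on the $C^s$ norm do not depend on $x$ and $y$.
\end{lemma}
{\it Proof.} Given $\varepsilon>0$, choose $b\in A$ so close in direction to $\ker\chi$ that $-\varepsilon|b|<\lambda(b)<0$ for all weights $\lambda$ of $V_{[\chi]}$. Write $t=n|b|$. By Theorem \ref{split},
\begin{equation}\label{slowgrowth}
\|Db^n|V_{[\chi]}\|=O(1),\qquad\|Db^{-n}|V_{[\chi]}\|=O(e^{\varepsilon t}).
\end{equation}
Let $B$ be a ball with $b^n(B)\subset B_0$ for all $n\ge0$. For large $n$ take a point $z$ satisfying (\ref{mix}) with $a=b^n$, and consider on $f_x(B)$ the map
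$$\Phi_n=b^{-n}\circ\pi_{b^ny}\circ b^n\circ\pi_z.$$

We follow the point $f(ux)$, $u\in B$, through the four factors. Put $\tau=e^{-\theta\kappa t}$. The point $f(ux)$ is within $O(\tau)$ of $f(uz)$. So its image under $\pi_z$ is within $O(\tau)$ of $f(uz)$ along the leaf. By (\ref{slowgrowth}), the next image is within $O(\tau)$ of $f(b^n(u)b^nz)$, hence of $f(b^n(u)b^ny)$. In particular, it lies in the domain of $\pi_{b^ny}$. Its projection is within $O(\tau)$ of $f(b^n(u)b^ny)$ along the leaf. Applying $b^{-n}$, we get
$$\|\Phi_n-\Phi_{x,y}\|_{C^0}=O(e^{-(\theta\kappa-\varepsilon)t}).$$

By the chain rule and induction on the order of the derivative, (\ref{slowgrowth}) implies that the restrictions of $b^{\pm n}$ to the leaves have $C^r$ norms $O(e^{(r+1)\varepsilon t})$. Only these restrictions occur in $\Phi_n$. So $\|\Phi_n\|_{C^r}=O(e^{c\varepsilon t})$, where $c$ depends only on $r$.

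All the estimates are uniform in $x$ and $y$, and $\theta\kappa$ does not depend on $\varepsilon$. For small $\varepsilon$ Lemma \ref{interp} gives the assertion. \qed

\begin{lemma}\label{along}
The maps $f_x$ are uniformly $C^s$ near $1$, and $Df_x(1)$ is an isomorphism from the Lie algebra of $N_\chi$ onto the fibre of $V_{[\chi]}$ at $f(x)$.
\end{lemma}
{\it Proof.} Fix $x$, and let $P$ be the orthogonal projection of $\R^\nu$ onto the tangent space of $W_x$ at $f(x)$. As $y\to x$, the maps $\Phi_{x,y}$ tend to the inclusion uniformly. By Lemma \ref{compare} they also tend to it in $C^1$. So, if $K$ is a smooth probability density on $X$ supported close to $x$, then
$$\Psi=P\int_X\Phi_{x,y}\,K(y)\,dy$$
is a $C^s$ chart of $W_x$ near $f(x)$. The function
$$\Psi(f_x(u))=P\int_Xf(uy)K(y)\,dy=P\int_Xf(y)K(u^{-1}y)\,dy$$
is $C^\infty$ in $u$. Hence $f_x$ is $C^s$ near $1$, and the maps $f_y=\Phi_{x,y}\circ f_x$ are uniformly $C^s$ there.

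As also $f_x=\Phi_{y,x}\circ f_y$, the rank of $Df_y(1)$ does not depend on $y$. The identity $f_x(vu)=f_{ux}(v)$ now shows that $f_x$ has constant rank. Being locally injective, it is an immersion. The dimensions agree by Lemma \ref{leaves}. \qed

\begin{theorem}\label{main}
Let $A\cong\Z^k$ act by automorphisms on a compact nilmanifold $X$, with a hyperbolic element and without rank-one factors. Let $A$ act on a closed manifold $M$ by $C^r$ diffeomorphisms, where $1<r\le\infty$. Then every equivariant H\"older homeomorphism $f:X\to M$ is a diffeomorphism of class $C^s$ for all $s<r$.
\end{theorem}
{\it Proof.} It is enough to treat non-integral $1<s<r<\infty$, and to show that $f$ is a diffeomorphism of class $C^t$ for all $t<s$. Let $Y_1,\dots,Y_p$ be a basis of $\n$ adapted to the decomposition $\bigoplus\n_\chi$. Choose $\omega\in C_c^\infty(\R)$ with integral one and with vanishing moments of orders $1,\dots,\lfloor s\rfloor$. Set
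$$J^i_\varepsilon g(x)=\int\omega(\tau)\,g(\exp(\varepsilon\tau Y_i)x)\,d\tau,\qquad
J_\varepsilon=J^1_\varepsilon\cdots J^p_\varepsilon.$$
By Lemma \ref{along} and Taylor's formula, $\|f-J_\varepsilon^if\|_{C^0}=O(\varepsilon^s)$. The operators $J^i_\varepsilon$ are uniformly bounded on $C^0$, and
$$f-J_\varepsilon f=\sum_iJ_\varepsilon^1\cdots J_\varepsilon^{i-1}(f-J_\varepsilon^if).$$
So $\|f-J_\varepsilon f\|_{C^0}=O(\varepsilon^s)$.

On the other hand, $J_\varepsilon$ is the convolution with a smooth function on $N$ whose derivatives of order $l$ have $L^1$ norm $O(\varepsilon^{-l})$. So $\|J_\varepsilon f\|_{C^l}=O(\varepsilon^{-l})$ for every integer $l$. By Lemma \ref{interp}, $f$ is of class $C^t$ for $t<ls/(l+s)$. Letting $l\to\infty$, we get all $t<s$. The differential of $f$ is invertible by Lemmas \ref{leaves} and \ref{along}. \qed

\section{Anosov actions}

Let $\Z^k$ act by $C^1$ diffeomorphisms on a compact infranilmanifold, and let one of its elements be Anosov. By the theorems of Franks, Manning and Walters (see \cite[\S2.2]{RW}), a bi-H\"older homeomorphism conjugates this action to an affine one with a hyperbolic element, called its {\sl linearization}. A subgroup of finite index fixes a point, and so it lifts to an action by automorphisms of a finite nilmanifold cover. Rank-one factors of the linearization are understood as those of this lifted action.

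\begin{corollary}\label{abelian}
Let $\Z^k$ act on a compact infranilmanifold by $C^r$ diffeomorphisms, $r>1$. Suppose that some element is Anosov and that the linearization has no rank-one factor. Then the conjugacy to the linearization is a diffeomorphism of class $C^s$ for all $s<r$.
\end{corollary}
{\it Proof.} Lift the conjugacy to the nilmanifold cover and apply Theorem \ref{main} to the subgroup of finite index just described. \qed

\begin{corollary}\label{lattice}
Let $\Delta$ be a lattice in a connected semisimple Lie group with finite centre, all of whose almost simple factors have real rank at least two. Let $\Delta$ act on a compact nilmanifold by $C^r$ diffeomorphisms, $r>1$. Suppose that the action lifts to the universal cover and has an Anosov element. Then its restriction to a subgroup of finite index is conjugate to an action by automorphisms, by a diffeomorphism of class $C^s$ for all $s<r$.
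\end{corollary}
{\it Proof.} Let $\rho$ be the action by automorphisms determined by the action on the fundamental group. By Manning's theorem it has a hyperbolic element. We use two results of \cite{BRW}.

The first (Theorem 1.3 there) holds for continuous actions: on a subgroup $\Delta_1$ of finite index there is a semiconjugacy to $\rho$ homotopic to the identity. Since $\Delta_1$ contains an Anosov element, this map is a bi-H\"older homeomorphism, by Franks and Manning.

The second is the step by which Theorem 1.7 there is reduced to \cite{RW}: for a $C^\infty$ action with an Anosov element, the lattice contains a free abelian subgroup on which $\rho$ has a hyperbolic element and no rank-one factor. We apply this to the $C^\infty$ action $\rho|_{\Delta_1}$ itself, and then apply Theorem \ref{main} to the resulting subgroup. \qed

\appendix
\section{Actions of class $C^r$ with no $C^r$ linearization} \label{sharp}

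Let $A\cong\Z^2$ be the group of totally positive units of a totally real cubic field. It acts on the ring of integers $\Z^3$, and so on $\T^3$. Fix an integer $r\ge1$ and let $A$ act on $\T^6=\T^3\times\T^3$ by $\rho(a)(x,y)=(ax,a^ry)$. This action satisfies (A1) and (A2).

\begin{proposition}
There are $C^r$ actions of $A$ on $\T^6$, arbitrarily $C^r$-close to $\rho$ on generators, which have Anosov elements and linearization $\rho$, but are not $C^r$-conjugate to any affine action.
\end{proposition}
{\it Proof.} Let $v\in\R^3$ be a common eigenvector, $av=\zeta(a)v$. Let $v^*$ be the linear form with $v^*\circ a=\zeta(a)v^*$ and $v^*(v)=1$. For a continuous real function $\varphi$ on $\T^3$ set $\varphi^a=\zeta(a)^{-r}\varphi\circ a$ and $f(x,y)=(x,y+\varphi(x)v)$. Then
\begin{equation}\label{skew}
f\rho(a)f^{-1}(x,y)=\bigl(ax,\ a^ry+\zeta(a)^r(\varphi^a-\varphi)(x)\,v\bigr).
\end{equation}
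Let $a_1,a_2$ generate $A$. The continuous functions $\varphi$ for which both $\varphi^{a_i}-\varphi$ are $C^r$ form a Banach space ${\mathcal B}$, with the norm
$$\|\varphi\|_{C^0}+\sum_i\|\varphi^{a_i}-\varphi\|_{C^r}.$$
We claim that ${\mathcal B}\not\subset C^r$.

For a non-zero integral linear form $\xi$ let
$$\psi_\xi(x)={\rm Re}\,\bigl((2\pi i\,\xi(v))^{-r}e^{2\pi i\xi(x)}\bigr).$$
Then $\psi_\xi^a=\psi_{\xi\circ a}$, and the $r$-th derivative of $\psi_\xi$ along $v$ at the origin equals $1$. Let $\xi\to\infty$ with direction tending to that of $v^*$. For each fixed $a$ we have $\|\psi_\xi^a\|_{C^0}\to0$ and $\limsup\|\psi_\xi^a\|_{C^r}\le C$, with $C$ independent of $a$.

Let $\varphi$ be the mean of the $\psi_\xi^a$ over a square of side $n$ in $A$. For suitable $\xi$ its norm in ${\mathcal B}$ is $O(1/n)$, while its $r$-th derivative along $v$ at the origin is still $1$. By the closed graph theorem this proves the claim.

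Take $\varphi\in{\mathcal B}$ which is not $C^r$, and multiply it by a small constant. The action (\ref{skew}) is of class $C^r$ and close to $\rho$, so it has Anosov elements. Suppose that a $C^r$ diffeomorphism $g$ conjugates it to an affine action. Then $g\circ f$ is a topological conjugacy between hyperbolic affine maps of the torus, so it is affine. This would make $f$ of class $C^r$, which it is not. \qed

\begin{thebibliography}{BRW2}
\bibitem[AGH]{AGH} L.~Auslander, L.~Green, F.~Hahn, {\it Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton, 1963.
\bibitem[BG]{BG} J.~Bochi, N.~Gourmelon, {\it Some characterizations of domination}, Math. Z. 263 (2009).
\bibitem[BM]{BM} S.~Bochner, D.~Montgomery, {\it Groups of differentiable and real or complex analytic transformations}, Ann. of Math. 46 (1945).
\bibitem[BFH]{BFH} A.~Brown, D.~Fisher, S.~Hurtado, {\it Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).
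\bibitem[BRW]{BRW} A.~Brown, F.~Rodriguez Hertz, Z.~Wang, {\it Global smooth and topological rigidity of hyperbolic lattice actions}, Ann. of Math. 186 (2017).
\bibitem[BRW2]{BRW2} A.~Brown, F.~Rodriguez Hertz, Z.~Wang, {\it Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023).
\bibitem[Bu]{Bu} C.~Butler, {\it Measurable rigidity of the cohomological equation for linear cocycles over hyperbolic systems}, Israel J. Math. 227 (2018).
\bibitem[DK]{DK} D.~Damjanovi\'c, A.~Katok, {\it Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\R^k$ actions}, Discrete Contin. Dyn. Syst. 13 (2005).
\bibitem[DX]{DX} D.~Damjanovi\'c, D.~Xu, {\it Diffeomorphism group valued cocycles over higher-rank abelian Anosov actions}, Ergodic Theory Dynam. Systems 40 (2020).
\bibitem[DG]{DG} J.~DeWitt, A.~Gogolev, {\it Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024).
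\bibitem[FKS]{FKS} D.~Fisher, B.~Kalinin, R.~Spatzier, {\it Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, J. Amer. Math. Soc. 26 (2013).
\bibitem[Go]{Go} A.~Gogolev, {\it Diffeomorphisms H\"older conjugate to Anosov diffeomorphisms}, Ergodic Theory Dynam. Systems 30 (2010).
\bibitem[GS]{GS} A.~Gorodnik, R.~Spatzier, {\it Mixing properties of commuting nilmanifold automorphisms}, Acta Math. 215 (2015).
\bibitem[HPS]{HPS} M.~Hirsch, C.~Pugh, M.~Shub, {\it Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[Ka]{Ka} B.~Kalinin, {\it Liv\v{s}ic theorem for matrix cocycles}, Ann. of Math. 173 (2011); arXiv:0808.0350.
\bibitem[KH]{KH} A.~Katok, B.~Hasselblatt, {\it Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.
\bibitem[KNT]{KNT} A.~Katok, V.~Ni\c{t}ic\u{a}, A.~T\"or\"ok, {\it Non-abelian cohomology of abelian Anosov actions}, Ergodic Theory Dynam. Systems 20 (2000).
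\bibitem[RH]{RH} F.~Rodriguez Hertz, {\it Global rigidity of certain abelian actions by toral automorphisms}, J. Mod. Dyn. 1 (2007).
\bibitem[RW]{RW} F.~Rodriguez Hertz, Z.~Wang, {\it Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. 198 (2014); arXiv:1304.1234.
\bibitem[Ro]{Ro} M.~Rovinsky, {\it Semi-linear representations of $PGL$}, arXiv preprint, June 2003.
\bibitem[Ru]{Ru} D.~Ruelle, {\it Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979).
\bibitem[SV]{SV} R.~Spatzier, K.~Vinhage, {\it Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024).
\end{thebibliography}
\end{document}
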